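\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Enc}{\operatorname{Enc}}
\newcommand{\RE}{\operatorname{Re}}
\newcommand{\IM}{\operatorname{Im}}
\newcommand{\h}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F_2}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\qed}{\hfill$\blacksquare$}

\begin{document}

\title{A very late return to equilibrium:\\ robust self-correction in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
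We show that there are spin systems in {\it three dimensions} which store a qubit passively at positive temperature, and which continue to do so when their Hamiltonian is perturbed in an {\it arbitrary} weak manner. In a box of size $L$ the qubit survives for a time $\exp(L^{\eta'})$, with $\eta'>0$. The admissible strength of the perturbation depends neither on $L$ nor on the temperature $0<T\le T_0$. The dynamics may be the unitary evolution of the spins together with a weakly coupled environment, or a quasi-local Markovian evolution that preserves the Gibbs state.

The proof combines three tools: a H\"older inequality in imaginary time, used by Fr\"ohlich and Merkli to control equilibrium states uniformly in the temperature; a free energy estimate obtained from a channel that removes excitations on all length scales; and an explicit variant of the recursive codes of Balasubramanian, Davydova and Lin.
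\end{abstract}

\section{Introduction}

The problem of {\it self-correction} asks for a many-body system that keeps a qubit, in contact with a heat bath and without external control, for a time that diverges with its size. The four-dimensional toric code has this property [DKLP, AHHH, CLBT]; see [BLPSW] for a review. A three-dimensional example was found only recently [BDL]; see also [Y2]. These results concern Hamiltonians that are exactly sums of commuting Pauli operators. A physical memory must do more: it has to fit into three dimensions and tolerate thermal noise and errors in the Hamiltonian {\it at the same time}. We prove that such a memory exists.

Our main result is Theorem \ref{memory}. It bounds the lifetime of the stored information from below, for all weak perturbations of a class of stabilizer Hamiltonians. Theorem \ref{codes} shows that this class contains three-dimensional models of bounded range and bounded density. The essential input is Theorem \ref{peierls}, a Peierls estimate for the Gibbs state of the perturbed, non-commuting Hamiltonian.

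We explain what has to be overcome. A classical Peierls argument removes a cluster of excitations and compares energies. In a quantum memory, the operator that removes a cluster acts on many more spins than there are excitations in the cluster. The naive bound on the change of the perturbation then exceeds the energy gained. In the known three-dimensional memories, moreover, the clusters are not connected loops, but are scattered over all length scales. Finally, expanding the Gibbs state in a perturbation of strength $\epsilon$ leads naturally to the condition that $\beta\epsilon$ be small, $\beta=1/T$, and this excludes low temperatures.

Fr\"ohlich and Merkli met the last difficulty in their work on return to equilibrium for an atom coupled to radiation. They resolved it [FM, Section 4] with the inequality
\begin{equation}
\frac{\tr(e^{-\beta H}Q)}{\tr e^{-\beta H}}\le
\left[\frac{\tr\big(e^{-\tau H}Qe^{-\tau H}\big)^{\beta/2\tau}}{\tr e^{-\beta H}}\right]^{2\tau/\beta},
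\qquad Q\ge0,\quad 0<\tau\le\beta/2,
\label{FM}
\end{equation}
in which $\tau$ is kept {\it fixed} as $\beta\to\infty$. Our analysis starts from the same inequality. In [FM] its right side is estimated by Wick's theorem. Here we take for $Q$ the exponential of the number of excitations in a given set. The right side is then bounded by a difference of {\it free energies}, which can be estimated by the variational principle without any expansion.

\medskip
{\it Definition.} A family of Hamiltonians in boxes of size $L$ is {\it robustly self-correcting} if the following holds for all sufficiently low temperatures and all sufficiently weak local perturbations, with thresholds independent of $L$ and of each other. A qubit encoded in the perturbed Gibbs state can be recovered after a time $\exp(L^{\eta'})$, for some $\eta'>0$, with an error tending to zero as $L\to\infty$.
\medskip

The encoding and the dynamics are specified in Section \ref{model}. Since the system remembers its initial state, robust self-correction is a lower bound on the time needed for return to equilibrium.

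Stability under perturbations at $T=0$ was proven in [BHM], and at $T>0$, for models with extensive energy barriers, in [RPBK]. It has recently been established at $T>0$ for the four-dimensional toric code and for classes of stabilizer codes sharing some of its structure [LMF, RT, PS]. We are not aware of a three-dimensional quantum memory for which the hypotheses of those papers have been verified. The closest result in three dimensions is due to Hayden [Ha]. For a variant of the code of [BDL], he proves thermal stability of the {\it unperturbed} Hamiltonian and stability under perturbations at {\it zero} temperature. A classical two-dimensional memory that is stable in both respects is constructed in [BDLT]. To our knowledge, Theorems \ref{codes} and \ref{memory} give the first robustly self-correcting quantum memory in three dimensions.

\subsection{The model}
\label{model}

Distances in $\Z^3$ are measured in the maximum norm. A {\it Pauli string} $P$ is a tensor product of matrices $1,X,Y,Z$, and $|P|$ is the number of qubits in its support. A {\it code of size $L$} consists of finitely many qubits and {\it checks}, located at sites of $\Z^3\cap[-7L,7L]^3$. To each check $j$ belongs a Pauli string $S_j$, acting on qubits within distance one of $j$. The $S_j$ commute and have a common eigenvector with eigenvalue $1$. We set
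\begin{equation}
Q_j=\tfrac12(1-S_j),\qquad N_A=\sum_{j\in A}Q_j,\qquad H_0=\sum_jQ_j ,
\end{equation}
where $A$ is any set of checks.

The {\it syndrome} $\partial P$ of $P$ is the set of checks that anticommute with $P$. The syndromes form a vector space $\cS$ over $\F$, with the symmetric difference as addition. For $s\in\cS$, let $\Pi_s$ be the projection onto the subspace where $Q_j=1$ exactly for $j\in s$. Then $\sum_s\Pi_s=1$ and $P\Pi_s=\Pi_{s+\partial P}P$. The range $\h_0$ of $\Pi_\emptyset$ is the {\it code space}. A {\it circuit} is a nonempty syndrome that is minimal under inclusion. By removing circuits one at a time, one sees that every syndrome is a disjoint union of circuits.

The qubits may interact with an {\it environment}. It is given by a Hilbert space $\h_E$ of any finite dimension (possibly one) and an arbitrary selfadjoint operator $H_E$. The total Hamiltonian and its Gibbs state are
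\begin{equation}
H=H_0+H_E+V,\qquad V=\sum_{P\ne1}P\otimes V_P,\qquad
\rho_\beta=\frac{e^{-\beta H}}{\tr e^{-\beta H}},
\end{equation}
where the $V_P$ are selfadjoint operators on $\h_E$. Scalar $V_P$ describe errors in the Hamiltonian of the code. The strength of $V$ is
\begin{equation}
\|V\|_\mu=\max_x\sum_{P:\,x\in\supp P}e^{\mu|P|}\|V_P\| .
\end{equation}
No symmetry or translation invariance is assumed, and $V$ need not have finite range.

A {\it decoder} is a choice of Pauli strings $E_s$, $s\in\cS$, with $\partial E_s=s$ and $E_\emptyset=1$. The unitary map $\psi\otimes\delta_s\mapsto E_s\psi$ identifies the space of the qubits with $\h_0\otimes\ell^2(\cS)$. As in [AHHH, CLBT, BDL], a density matrix $\alpha$ on $\h_0$ is encoded by
\begin{equation}
\Enc(\alpha)=\alpha\otimes\tr_{\h_0}\rho_\beta .
\end{equation}
It is read out by taking the partial trace over $\ell^2(\cS)\otimes\h_E$, that is, by measuring $s$ and applying $E_s$. The dynamics is generated by
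\begin{equation}
\cL=-i[H,\,\cdot\,]+\cD,
\end{equation}
where $\cD$ is any Lindblad generator with $\cD\rho_\beta=0$. The case $\cD=0$ is included.

A linear map on operators is called {\it $w$-body} if it is a sum of maps $\varrho\mapsto(P\otimes Y)\varrho(P'\otimes Y')$ with $|P|,|P'|\le w$, where $Y,Y'$ act on $\h_E$. We write $\|\cdot\|_\diamond$ for the completely bounded trace norm, and $\delta_w(\cD)$ for the distance, in this norm, from $\cD$ to the space of $w$-body maps.

We impose three conditions on the code. They involve constants $K\ge2$ and $\kappa\ge1$.
\begin{itemize}
\item[(A1)] There is a graph $\cG$ with at most $KL^3$ vertices, all of degree at most $K$. Its vertices include the qubits and the checks, and each check is adjacent to the qubits on which it acts. Any two vertices are joined by a path with at most $K(1+\log L)$ vertices. Any two qubits or checks at distance at most $r$, $r\ge1$, are joined by a path with at most $K(1+\log r)$ vertices. Every circuit $c$ is contained in a connected set of at most $K|c|$ vertices.
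\item[(A2)] Every circuit $c$ is the syndrome of a Pauli string $E_c$ such that $c\cup\supp E_c$ has diameter at most $K|c|^\kappa$ in $\Z^3$.
\item[(A3)] Let $1\le r\le L/K$. A Pauli string with empty syndrome that is supported within distance $r$ of a qubit $x$ is, up to a phase, a product of checks located within distance $Kr$ of $x$.
\end{itemize}

{\it Discussion of assumptions (A1)--(A3).} The additional vertices of $\cG$ should be thought of as cubes of all sizes. Condition (A1) says that a circuit has entropy proportional to its energy, although it may be very far from connected in $\Z^3$. Condition (A2) says that an excitation of low energy can be created locally. Condition (A3) is a form of the local topological order condition of [BHM]. None of the conditions refers to $V$, and the relations among the checks need not be generated by local ones.

\begin{theorem}
\label{codes}
There are constants $\ell,K,\kappa$ such that, for every $L=\ell^k$, $k\ge1$, there is a code of size $L$ that satisfies (A1)--(A3), has $\dim\h_0=2$, and has at most $300$ qubits and checks per site of $\Z^3$.
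\end{theorem}
The codes are constructed in Section \ref{construction}.

\section{Main results}

The following theorem applies, in particular, to the codes of Theorem \ref{codes}.

\begin{theorem}[Robust self-correction]
\label{memory}
Assume (A1)--(A3) and put $\eta=1/\kappa$. There are a decoder, depending only on the code, and positive constants $a_0,\epsilon_0,c_0,L_0$, depending only on $K$ and $\kappa$, with the following property. Let $L\ge L_0$, $w=c_0L^\eta$, and suppose that
\begin{equation}
a\ge a_0,\qquad\beta\ge4a,\qquad\|V\|_{3Ka}\le\epsilon_0 .
\label{regime}
\end{equation}
Then, for every environment, every $\cD$ as above, every density matrix $\alpha$ on $\h_0$ and all $t\ge0$,
\begin{equation}
\big\|e^{t\cL}\Enc(\alpha)-\Enc(\alpha)\big\|_1\le
t\Big[(1+\|\cD\|_\diamond)\,e^{-aw}+2\delta_w(\cD)\Big].
\label{main}
\end{equation}
The same bound holds if $\alpha$ is entangled with an inert reference system.
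\end{theorem}

With $a=a_0$, condition (\ref{regime}) describes a full rectangle $T\le1/(4a_0)$, $\|V\|_{3Ka_0}\le\epsilon_0$ in the phase diagram. The read-out requires no knowledge of $V$, $\beta$ or the environment. If $V$ contains only strings with $|P|\le n_0$, then $\|V\|_\mu\le e^{\mu n_0}\|V\|_0$. One can then take $a$ proportional to $\min(\beta,\log(1/\|V\|_0))$, once this number is large enough.

For $\cD=0$ the theorem gives a lifetime of order $\exp(c_0aL^\eta)$ under the exact dynamics of code and environment. No weak coupling limit is taken, and the environment may be gapless and strongly interacting. In the Markovian setting, with $V$ of finite range and no environment, one may take for $\cD$ the detailed balance generator of [CKG]. Its terms are time averages of Heisenberg operators with exponentially decaying weights. The Lieb--Robinson bound therefore gives $\|\cD\|_\diamond\le CL^3$ and $\delta_w(\cD)\le CL^3\exp(-w^{1/3}/C)$, where $C$ depends on $\beta$ and on the range. The lifetime is again a stretched exponential in $L$.

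The proof of Theorem \ref{memory} rests on the following property of the Gibbs state.

\begin{theorem}
\label{peierls}
Assume (A1)--(A3). There are $a_0,\epsilon_0>0$, depending only on $K$ and $\kappa$, such that (\ref{regime}) implies
\begin{equation}
\tr\Big(\rho_\beta\prod_{j\in A}Q_j\Big)\le e^{-a|A|}
\end{equation}
for every set $A$ of checks and every environment.
\end{theorem}

{\it Remark.} The constants are very poor, and the codes are not translation invariant. The operators $V_P$ must be bounded, so linear coupling to a Bose field is not covered. As in [BDL], we do not discuss how $\Enc(\alpha)$ is prepared.

Theorem \ref{peierls} is proven in Section \ref{peierlsproof}.

\section{Proof of Theorem \ref{memory}}

We call a set $B$ of vertices of $\cG$ {\it attached to} a set $A$ if $A\subset B$ and every connected component of $B$ meets $A$. Such a set is determined by exploring it from $A$, in a fixed order, and recording for each of its vertices which neighbours belong to $B$. Hence
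\begin{equation}
\#\{B\text{ attached to }A:\ |B|=n\}\le2^{Kn}.
\label{count}
\end{equation}
In particular, this bounds the number of connected sets of $n$ vertices through a given vertex. We also note that $|\partial P|\le K|P|$, and we set $b=(K+2)\log2$.

\subsection{Mechanism of the proof}

Given a decoder, define
\begin{equation}
\sigma(P,s)=E_{s+\partial P}\,P\,E_s .
\end{equation}
Up to a phase this is a Pauli string with empty syndrome. On $\h_0\otimes\ell^2(\cS)$ we have
\begin{equation}
P(\psi\otimes\delta_s)=\sigma(P,s)\psi\otimes\delta_{s+\partial P}.
\label{action}
\end{equation}
Thus $P$ does no harm in the sector $s$ if $\sigma(P,s)$ is a phase times a product of checks. The next result says that the influence of $P$ spreads only along sets in which excitations have positive density.

\begin{theorem}[Locality of the decoder]
\label{decoder}
Assume (A1)--(A3). There are a decoder and a constant $K_1\ge1$, depending only on $K$ and $\kappa$, with the following properties. For $s\in\cS$ and a Pauli string $P$, call a set $J$ of vertices {\rm dense} if it is connected, meets $\supp P$, and satisfies
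\begin{equation}
|J|\le K_1\big(|P|+|s\cap J|\big).
\label{dense}
\end{equation}
\begin{itemize}
\item[(i)] If $\Gamma\in\cS$ and $\sigma(P,s)$ anticommutes with $E_\Gamma$, then some dense set meets $\Gamma$.
\item[(ii)] If $\sigma(P,s)$ is not a phase times a product of checks, then some dense set has at least $L^\eta/K_1$ vertices.
\end{itemize}
\end{theorem}

Part (i) is used in Section \ref{peierlsproof}. We now deduce Theorem \ref{memory} from part (ii) and Theorem \ref{peierls}. We may assume that $a_0\ge4bK_1$, and we put $c_0=1/(16K_1^2)$.

Call $s$ {\it exceptional} if there is a connected set $J$ with $|J|\ge L^\eta/K_1$ and $|s\cap J|\ge|J|/(2K_1)$. Let $\Pi$ be the sum of the $\Pi_s$ over all other syndromes. Summing over $J$ and over the subsets of $J$, we obtain from (\ref{count}) and Theorem \ref{peierls}
\begin{equation}
q:=\tr\rho_\beta(1-\Pi)\le KL^3\sum_{n\ge L^\eta/K_1}2^{Kn}2^ne^{-an/(2K_1)}\le KL^3e^{-4aw}.
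\label{rare}
\end{equation}
Let $|P|\le w$. A dense set with $|J|\ge L^\eta/K_1$ satisfies $|s\cap J|\ge|J|/K_1-w\ge|J|/(2K_1)$. If $s$ is not exceptional, it follows that $\sigma(P,s)$ acts on $\h_0$ as a scalar.

Add a spare copy of $\h_0$, on which the dynamics does not act, and let $\varrho=\rho_\beta\otimes\alpha$. Let $U$ be the unitary that exchanges the two copies of $\h_0$. Then $\Enc(\alpha)$ is the partial trace of $U\varrho U^*$ over the spare copy. The operator $U$ commutes with $H_0$, with $\Pi$ and with all operators on $\h_E$. By (\ref{action}),
\begin{equation}
PU\Pi=UP\Pi\qquad\text{if }|P|\le w.
\label{commute}
\end{equation}
For a linear map $\cM$ on the operators of code and environment, put
\[
\Delta(\cM)=\cM(U\varrho U^*)-U\cM(\varrho)U^* .
\]
Then $\|\Delta(\cM)\|_1\le2\|\cM\|_\diamond$, and $\Delta$ vanishes on the commutator with $H_0+H_E$. If $\cM$ is $w$-body, (\ref{commute}) shows that the two terms cancel when $\varrho$ is replaced by $\Pi\varrho\Pi$. Since $\|\varrho-\Pi\varrho\Pi\|_1\le2q^{1/2}$, we get $\|\Delta(\cM)\|_1\le4q^{1/2}\|\cM\|_\diamond$ in this case.

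Now split $V$ into the terms with $|P|\le w$ and the rest. These two parts have norms at most $KL^3\epsilon_0$ and $KL^3\epsilon_0e^{-3Kaw}$, respectively. Split $\cD$ into a best $w$-body approximation, whose norm is at most $2\|\cD\|_\diamond$, and a remainder. As $\cL\varrho=0$, we find
\[
\|\cL\Enc(\alpha)\|_1\le\|\Delta(\cL)\|_1\le
2\delta_w(\cD)+4KL^3\epsilon_0e^{-3Kaw}+8\big(KL^3\epsilon_0+\|\cD\|_\diamond\big)q^{1/2}.
\]
By (\ref{rare}), the right side is bounded by the square bracket in (\ref{main}) if $L_0$ is large enough. Since $e^{t\cL}$ contracts the trace norm, integration in $t$ gives (\ref{main}). A reference system changes nothing in this argument.\qed

\subsection{Proof of Theorem \ref{decoder}}

The circuits of $\cS$ are the circuits of a binary matroid. We use the following standard fact [O, Section 4.1]. For any set $u$ of checks, write $j\sim j'$ if $j=j'$ or if some circuit contained in $u$ contains both $j$ and $j'$. Then $\sim$ is an equivalence relation on $u$. We call its classes the {\it blocks} of $u$.

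A syndrome $s$ is a disjoint union of circuits, each of which lies in one block. So the blocks of $s$ are syndromes. Fix, once and for all, a decomposition of every syndrome into disjoint circuits, and fix the strings $E_c$ of (A2). To define $E_s$, apply the fixed decomposition {\it to each block of $s$ separately}, multiply the corresponding $E_c$, and drop the phase.

In what follows, $C$ denotes constants depending only on $K$ and $\kappa$. Suppose first that $P$ acts on a single qubit $x$. Let $u=s\cup\partial P$, and let $u_0$ be the union of the blocks of $u$ that meet $\partial P$. Any other block of $u$ is contained in both $s$ and $s+\partial P$, and is a block of each of them. Its contributions to $E_s$ and $E_{s+\partial P}$ cancel. Hence $\sigma(P,s)$ is, up to a phase, the product of $P$ and of strings $E_c$ with $c\subset u_0$.

Let $n-1$ be the largest size of a circuit contained in $u_0$, with $n=1$ if there is none. Every element of $u_0$ lies in $\partial P$, or shares a circuit contained in $u_0$ with an element of $\partial P$. By (A2), both $u_0$ and the support of $\sigma(P,s)$ lie within distance $r=3Kn^\kappa$ of $x$.

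Take a largest circuit in $u_0$, enclose it in a connected set as in (A1), and join it to $x$ by a path with at most $K(1+\log r)$ vertices. (If $n=1$, take the set $\{x\}$.) This gives a connected set $J_0\ni x$ with
\[
n\le|J_0|\le Cn,\qquad|s\cap J_0|\ge n-1-K .
\]
In particular $n\le(K+1)(1+|s\cap J_0|)$. Thus $J_0$ is dense, and it remains dense if we extend it by a path with at most $Cn$ vertices, provided $K_1$ is large enough.

If $r\le L/K$, then by (A3) $\sigma(P,s)$ is a phase times a product of checks within distance $Kr$ of $x$. So (ii) is void. In (i), one of these checks must belong to $\Gamma$, and we join it to $x$ by a path with at most $K(1+\log Kr)\le Cn$ vertices. If $r>L/K$, then $n\ge L^\eta/C$, which gives (ii). In (i) the set $\Gamma$ is nonempty, and we join it to $x$ by a path with at most $K(1+\log L)\le Cn$ vertices.

For general $P$, write $P$ as a product of single-qubit factors $P_1,\dots,P_{|P|}$, and put $s_i=s+\partial P_1+\dots+\partial P_{i-1}$. Up to a phase, $\sigma(P,s)=\prod_i\sigma(P_i,s_i)$. The hypothesis of (i), or of (ii), therefore holds for one of the factors. Since $1+|s_i\cap J|\le(K+1)(|P|+|s\cap J|)$, both claims follow after multiplying $K_1$ by $K+1$.\qed

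\section{Proof of Theorem \ref{peierls}}
\label{peierlsproof}

We use the decoder of Theorem \ref{decoder} and fix the constants
\begin{equation}
K_2=8(K+K_1),\qquad a_0=\theta=4bK_2,\qquad\epsilon_0=\frac1{24K_2}.
\label{constants}
\end{equation}
We may assume $A\neq\emptyset$, and we write $N=N_A$. The following statement says that halving the cost of the excitations in $A$ has little effect on the free energy.

\begin{proposition}
\label{free}
If $\beta\ge2\theta$ and $\|V\|_{3K\theta}\le\epsilon_0$, then
\begin{equation}
\tr e^{-\beta(H-N/2)}\le e^{\beta|A|/16}\,\tr e^{-\beta H}.
\end{equation}
\end{proposition}

We first show how the theorem follows. Put $\tau=2a$ and $p=\beta/\tau\ge2$, and let $\|\cdot\|_p$ denote the Schatten norms. H\"older's inequality, applied to $e^{aN}\rho_\beta^{1/p}\cdot\rho_\beta^{1/2-1/p}$, gives
\begin{equation}
\tr\big(\rho_\beta e^{2aN}\big)=\big\|e^{aN}\rho_\beta^{1/2}\big\|_2^2\le
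\frac{\|e^{aN}e^{-\tau H}\|_p^2}{(\tr e^{-\beta H})^{2/p}} .
\label{holder}
\end{equation}
This is (\ref{FM}) with $Q=e^{2aN}$. The operator $Y(t)=e^{taN}e^{-t\tau H}$ solves
\[
Y'(t)=\Xi(t)Y(t),\qquad\Xi(t)=aN-\tau e^{taN}He^{-taN},\qquad Y(0)=1 .
\]
Therefore $Y(1)$ is the limit, as $n\to\infty$, of the time-ordered product of the factors $e^{\RE\Xi(l/n)/n}\,e^{i\IM\Xi(l/n)/n}$, $l=1,\dots,n$. We apply H\"older's inequality again, with exponent $np$ for the positive factors and $\infty$ for the unitary ones. This yields a time-dependent form of a classical matrix inequality [Co],
\begin{equation}
\|e^{aN}e^{-\tau H}\|_p^p\le\max_{0\le t\le1}\tr e^{\,p\RE\Xi(t)} .
\label{trotter}
\end{equation}
The operator $N$ commutes with $H_0+H_E$. Moreover,
\[
e^{taN}Pe^{-taN}=P\exp\Big(ta\sum_{j\in A\cap\partial P}(1-2Q_j)\Big).
\]
For $0\le t\le 1$ this differs from $P$ by at most $e^{aK|P|}$ in norm. It equals $P$ unless $\supp P$ contains one of the at most $K|A|$ qubits adjacent to $A$. Hence
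\[
\|e^{taN}He^{-taN}-H\|\le K|A|\epsilon_0\le|A|/16,
\]
and so $p\RE\Xi(t)\le-\beta(H-N/2)+\beta|A|/16$. By Proposition \ref{free}, the right side of (\ref{trotter}) is at most $e^{\beta|A|/8}\tr e^{-\beta H}$. Inserting this into (\ref{holder}), we see that $\beta$ drops out:
\[
\tr\big(\rho_\beta e^{2aN}\big)\le e^{\tau|A|/4}=e^{a|A|/2}.
\]
Since $\prod_{j\in A}Q_j\le e^{-2a|A|}e^{2aN}$, Theorem \ref{peierls} follows.

\medskip
{\it Proof of Proposition \ref{free}.} We construct a channel that lowers the free energy of any state with many excitations in $A$. It changes the syndrome by a random amount, drawn from a Gibbs distribution at the auxiliary inverse temperature $\theta$. The randomness is needed because a sharp rule for selecting the excitations to be removed would be too sensitive to the action of $V$.

\subsection{A random change of the syndrome}

A {\it move} is a pair $\nu=(B,\Gamma)$, where $B$ is attached to $A$, $\Gamma\in\cS$ and $\Gamma\subset B$. By (\ref{count}), $\sum_\nu e^{-b|B|}\le1$. Consequently, every probability distribution $(q_\nu)$ on moves satisfies
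\begin{equation}
-\sum_\nu q_\nu\log q_\nu\le b\sum_\nu q_\nu|B| .
\label{shannon}
\end{equation}
For $s\in\cS$ we define the energy gain, the weight and the probability of a move by
\begin{gather*}
g_s(\Gamma)=|s|-|s+\Gamma|=2|s\cap\Gamma|-|\Gamma|,\\
W_s(\nu)=e^{\theta g_s(\Gamma)-2b|B|},\qquad Z_s=\sum_\nu W_s(\nu),\qquad p_s(\nu)=W_s(\nu)/Z_s .
\end{gather*}
Averages with respect to $p_s$ are denoted by $\av{\,\cdot\,}_s$. Inequality (\ref{shannon}), applied to $p_s$, reads $\theta\av{g_s}_s\ge b\av{|B|}_s+\log Z_s$.

To bound $Z_s$ from below, decompose $s$ into disjoint circuits. Let $\Gamma$ be the union of those that meet $A$, and let $B$ be the union of $A$ and of the connected sets that (A1) assigns to them. This is a move, with $g_s(\Gamma)=|\Gamma|\ge|s\cap A|$ and $|B|\le|A|+K|\Gamma|$. Thus $\log Z_s\ge(\theta-2bK)|s\cap A|-2b|A|$. With (\ref{constants}) we obtain
\begin{equation}
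\av{g_s}_s\ge\frac{\av{|B|}_s}{4K_2}+\frac{|s\cap A|}2-\frac{|A|}{16}.
\label{gain}
\end{equation}

Fix $s$ and a Pauli string $P\ne1$. Call a move {\it bad} if $\Gamma$ meets $\partial P$, or if $E_\Gamma$ anticommutes with $\sigma(P,s+\Gamma)$. We claim that
\begin{equation}
p_s(\nu\text{ is bad})\le e^{\theta|P|}\sum_{x\in\supp P}p_s(x\in B).
\label{bad}
\end{equation}
This estimate is the reason why the large support of $E_\Gamma$ does no harm.

To prove it, we assign to each bad move a qubit $x\in\supp P$, a connected set $J\ni x$ meeting $B$, and a syndrome $\Gamma_1$, such that
\begin{equation}
\Gamma_1\subset(s+\Gamma)\cap J,\qquad|J|\le K_2(|P|+|\Gamma_1|).
\label{witness}
\end{equation}
If $\Gamma$ contains a check $j\in\partial P$, take $x\in\supp P$ adjacent to $j$, $J=\{x,j\}$ and $\Gamma_1=\emptyset$. Otherwise, Theorem \ref{decoder}(i) provides a set $J_1$ that meets $\Gamma$ and is dense for the pair $s+\Gamma$, $P$. Choose $x\in J_1\cap\supp P$. Decompose $s+\Gamma$ into disjoint circuits, and let $\Gamma_1$ be the union of those that meet $J_1$. Let $J$ be the union of $J_1$ and of the connected sets assigned to these circuits by (A1). Then $|(s+\Gamma)\cap J_1|\le|\Gamma_1|$ and $|J|\le|J_1|+K|\Gamma_1|$, so (\ref{witness}) follows from (\ref{dense}).

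The pair $\nu'=(B',\Gamma')=(B\cup J,\Gamma+\Gamma_1)$ is again a move, and $x\in B'$. Since $\Gamma_1\subset s+\Gamma$, its gain is $g_s(\Gamma)+|\Gamma_1|$. By (\ref{witness}) and (\ref{constants}),
\[
\frac{p_s(\nu')}{p_s(\nu)}\ge e^{\theta|\Gamma_1|-2b|J|}\ge e^{2b|J|-\theta|P|}.
\]
The move $\nu$ can be recovered from $\nu'$ and the triple $(J,J\cap B,\Gamma_1)$. Given $x$ and $|J|=n$, there are at most $2^{Kn}4^n=e^{bn}$ such triples. Summing over $x$, $n$ and $\nu'$, and using $\sum_{n\ge1}e^{-bn}\le1$, we arrive at (\ref{bad}).

\subsection{The channel and its effect on the energy}

For two Pauli strings, with or without phases, let $(P,P')=\pm1$ be defined by $PP'=(P,P')P'P$. This sign is multiplicative in each argument. We set
\begin{equation}
R_\nu=E_\Gamma\sum_s p_s(\nu)^{1/2}\,(E_\Gamma,E_{s+\Gamma})\,\Pi_s .
\end{equation}
Then $\sum_\nu R_\nu^*R_\nu=1$, the $R_\nu$ commute with all operators on $\h_E$, and
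\begin{equation}
\sum_\nu R_\nu^*H_0R_\nu=H_0-\sum_s\av{g_s}_s\Pi_s .
\label{H0}
\end{equation}
Let $P\neq1$ be a Pauli string and write $s'=s+\partial P$. Using $E_\Gamma PE_\Gamma=(E_\Gamma,P)P$, one finds
\[
\sum_\nu R_\nu^*PR_\nu\Pi_s=f_P(s)\,P\Pi_s,\qquad
f_P(s)=\sum_\nu\sqrt{p_s(\nu)p_{s'}(\nu)}\;\big(E_\Gamma,\sigma(P,s+\Gamma)\big).
\]
Let $\zeta$ be the left side of (\ref{bad}), and put $M=e^{2\theta K|P|}$. For every move, $W_{s'}(\nu)\le MW_s(\nu)$. For a move that is not bad, $W_{s'}(\nu)=W_s(\nu)$ and the sign in $f_P(s)$ is $+1$. Hence $Z_{s'}\le(1+M\zeta)Z_s$, and the moves that are not bad contribute to $f_P(s)$ the amount
\[
f^+=(1-\zeta)(Z_s/Z_{s'})^{1/2}\ge1-\zeta-M\zeta/2 .
\]
By the Schwarz inequality, the bad moves contribute at most $1-f^+$ in modulus. Together with (\ref{bad}) this shows that
\begin{equation}
0\le1-f_P(s)\le2(1-f^+)\le3M\zeta\le3e^{3K\theta|P|}\sum_{x\in\supp P}p_s(x\in B).
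\label{f}
\end{equation}
Put $D_P=\sum_s(1-f_P(s))\Pi_s\ge0$, so that $\sum_\nu R_\nu^*PR_\nu=P-PD_P$. The left side of this identity is selfadjoint. Therefore $P$ commutes with $D_P$, and $-PD_P\otimes V_P\le\|V_P\|D_P$. We sum over $P$ and use (\ref{f}), the bound on $\|V\|_{3K\theta}$, and $\sum_xp_s(x\in B)\le\av{|B|}_s$. With (\ref{H0}), the result is
\begin{equation}
\sum_\nu R_\nu^*HR_\nu\le H-\sum_s\Big(\av{g_s}_s-3\epsilon_0\av{|B|}_s\Big)\Pi_s .
\label{energy}
\end{equation}

\subsection{The entropy balance}

For a density matrix $\varrho$, let $S(\varrho)$ be its von Neumann entropy and $F(\varrho)=\tr\varrho H-TS(\varrho)$. The variational principle states that $F(\varrho)\ge F_0:=-T\log\tr e^{-\beta H}$.

Put $q_\nu=\tr R_\nu\varrho R_\nu^*=\sum_sp_s(\nu)\tr\varrho\Pi_s$ and, if $q_\nu>0$, $\varrho_\nu=R_\nu\varrho R_\nu^*/q_\nu$. We have $\varrho=\sum_\nu\varrho^{1/2}R_\nu^*R_\nu\varrho^{1/2}$, and the term with index $\nu$ has the same eigenvalues as $q_\nu\varrho_\nu$. The entropy of a mixture exceeds the average entropy of its components by at most the entropy of the weights. By (\ref{shannon}), therefore,
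\[
S(\varrho)\le\sum_\nu q_\nu S(\varrho_\nu)+b\sum_s\av{|B|}_s\tr\varrho\Pi_s .
\]
Combining this with (\ref{energy}), we get
\[
F_0\le\sum_\nu q_\nu F(\varrho_\nu)\le
F(\varrho)-\sum_s\Big(\av{g_s}_s-(3\epsilon_0+bT)\av{|B|}_s\Big)\tr\varrho\Pi_s .
\]
For $\beta\ge2\theta$ we have $3\epsilon_0+bT\le1/(4K_2)$. So (\ref{gain}) gives
\[
F(\varrho)-\tfrac12\tr\varrho N\ge F_0-|A|/16 .
\]
The minimum of the left side over $\varrho$ is $-T\log\tr e^{-\beta(H-N/2)}$. This proves Proposition \ref{free}.\qed

\section{Proof of Theorem \ref{codes}}
\label{construction}

The idea of the construction comes from [BDL]. One alternates between a step that raises the energy of excitations, at the price of a higher density of qubits, and a step that lowers the density again. For the first step we use the thickening of [Hs]. For the second we use a local version of the layer codes of Williamson and Baspin [WB], written algebraically as in [Y1, YCHLW]. The multiscale count of excitations in Section \ref{iteration} is in the spirit of [BH, BDL]. We give all details, because we need (A1)--(A3) and not only thermal stability.

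A {\it complex} $C$ is a sequence $C_2\to C_1\to C_0$ of vector spaces over $\F$, with $\partial^2=0$ and with finite bases whose elements are called cells. We identify a chain with its set of cells. Each cell $u$ has a position $y(u)=(y_0(u),y_1(u),y_2(u))\in\Z^3$, and the cells of $\partial u$ are required to lie within distance one of $u$. The {\it load} of $C$ is the largest number of cells at one site. The dual complex $C^*$ has $C_n^*=C_{2-n}$ and the transposed boundary map.

A complex defines a code. There is a qubit for each $1$-cell $q$, a check $\prod_{q\in\partial z}Z_q$ for each $2$-cell $z$, and a check $\prod_{q:\,x\in\partial q}X_q$ for each $0$-cell $x$. The code space has dimension $2^{\dim H_1(C)}$. The string $\prod_{q\in f}Z_q$ has syndrome $\partial f$, and it is a product of checks if $f$ is a boundary. Strings of type $X$ are described in the same way by $C^*$. A linear map has {\it range} $r$ if it sends each cell to a sum of cells within distance $r$ of it.

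\begin{proposition}
\label{step}
There are integers $m$ and $\ell\ge30$ with the following property. To every complex $C$ of load at most $300$ one can assign a complex $C'$ of load at most $300$, each of whose cells lies within distance $3\ell$ of $\ell y(u)$ for some cell $u$ of $C$, such that:
\begin{itemize}
\item[(a)] There are chain maps $\iota:C\to C'$ and $\pi_i:C'\to C$, and linear maps $h_i:C'_n\to C'_{n+1}$ $(n=0,1;\ i=1,\dots,m)$, with
\begin{equation}
\pi_i\iota=1,\qquad1+\iota\pi_i=\partial h_i+h_i\partial\quad\text{on }C_1'.
\label{homotopy}
\end{equation}
All these maps have range $10\ell$, if each cell $u$ of $C$ is placed at $\ell y(u)$.
\item[(b)] For every $s\in C_0'$ there is an $i$ with $|\pi_is|\le|s|/2$.
\item[(c)] A $1$-cycle of $C'$ supported within distance $r\le\ell$ of a site is the boundary of a $2$-chain supported within distance $r+5$ of that site.
\end{itemize}
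Statements (a)--(c) also hold for the pair $C^*$, $(C')^*$.
\end{proposition}

We first use this proposition to prove the theorem.

\subsection{Iteration}
\label{iteration}

Let $C^k$ consist of a single $1$-cell at the origin, and put $C^j=(C^{j+1})'$ for $0\le j<k$. Our code is the one defined by $C^0$. By (\ref{homotopy}), $H_1(C^0)\cong H_1(C^k)=\F$, so $\dim\h_0=2$.

We measure distances by placing each cell $u$ of $C^j$ at $\ell^jy(u)$. All cells then lie within distance $6L$ of the origin. The maps of Proposition \ref{step} for the pair $C^{j+1}$, $C^j$ have range $10\ell^{j+1}$, and the composition $\iota^j:C^j\to C^0$ has range $20\ell^j$. A circuit consists of checks of one type, and a Pauli string has empty syndrome only if its $X$ and $Z$ parts both do. By duality it therefore suffices to treat strings of type $Z$.

{\it Verification of (A3).} Let $f_0$ be a $1$-cycle of $C^0$ supported within distance $r$ of a site, where $1\le r\le L/\ell$. Let $n$ be the least integer with $\ell^n\ge r$; then $n<k$. The chains $f_{j+1}=\pi_1f_j$ are cycles, and $f_j=\partial h_1f_j+\iota f_{j+1}$. The cycle $f_n$ lies within distance $21\ell^n$ of the site. By (c), $f_n=\partial\varphi$ with $\varphi$ within distance $28\ell^n$. Hence
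\[
f_0=\partial\Big(\iota^n\varphi+\sum_{j<n}\iota^jh_1f_j\Big),
\]
and the $2$-chain in brackets lies within distance $60\ell^n\le60\ell r$ of the site.

{\it The history of a circuit.} Let $s_0=c\in\partial C^0_1$ be a circuit. By (b), we can choose $i(j)$ such that $s_{j+1}=\pi_{i(j)}s_j$ satisfies $|s_{j+1}|\le|s_j|/2$. Each $s_j$ is a boundary, and $s_k=0$. Let $n$ be the first index with $s_n=0$. Then $2^{n-1}\le|c|$, and the disjoint union $\mathcal T$ of the $s_j$ has at most $2|c|$ elements. Applying $\partial$ to (\ref{homotopy}) shows that the map
\[
\Theta_j=1+\iota\pi_{i(j)}+\partial h_{i(j)}
\]
vanishes on boundaries in $C^j_0$. It has range $20\ell^{j+1}$.

Link a cell of $s_j$ to a cell of $s_j$ or of $s_{j+1}$ if their distance is at most $40\ell^{j+1}$. We claim that this makes $\mathcal T$ connected. Take one connected component, and write $s_j=s_j'+s_j''$, where $s_j'$ is the part in that component. The chains $\Theta_js_j'$ and $\Theta_js_j''$ have disjoint supports and sum zero, so both vanish. Likewise $\pi_{i(j)}s_j'$ and $\pi_{i(j)}s_j''$ are disjoint. Their union is $s_{j+1}$, and their cells are linked to $s_j'$ and to $s_j''$, respectively. So $\pi_{i(j)}s_j'=s_{j+1}'$. It follows that $s_0'\ne0$, that $s_j'=\partial h_{i(j)}s_j'+\iota s_{j+1}'$, and that
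\begin{equation}
s_0'=\partial\sum_{j<n}\iota^jh_{i(j)}s_j' .
\label{filling}
\end{equation}
Thus $s_0'$ is a nonempty syndrome contained in $c$, and $s_0'=c$ by minimality. As this holds for every component, there is only one.

{\it Verification of (A2).} Since $\mathcal T$ is connected, $c$ has diameter at most $80|c|\ell^n$. Formula (\ref{filling}) exhibits $c$ as the boundary of a chain within distance $50\ell^n$ of $c$. Since $\ell^n\le\ell|c|^{\log_2\ell}$, (A2) holds with $\kappa=1+\log_2\ell$.

{\it Verification of (A1).} The vertices of $\cG$ are the cells of $C^0$ and the pairs $(j,y)$ with $0\le j\le k$, $y\in\Z^3$, $|y|\le7\ell^{k-j}$. We join each cell $u$ to the cells of $\partial u$ and to $(0,y(u))$. We join $(j,y)$ to $(j,y')$ if $|y-y'|=1$, and to $(j+1,\lfloor y/\ell\rfloor)$ if $j<k$. The degrees are bounded, and there are $O(L^3)$ vertices. Two sites at distance $r\geq 1$ are joined by ascending $\min(k,\lceil\log_\ell r\rceil)$ levels, taking at most $14$ horizontal steps, and descending. Any two vertices can be joined in this way through level $k$. This gives the required bounds on paths.

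Finally, assign to a cell $u\in s_j$ the vertex $(j,y(u))$. The vertices assigned to linked cells are at distance at most $40\ell$ in $\cG$. Since $\mathcal T$ is connected and $|\mathcal T|\le2|c|$, the circuit $c$ lies in a connected set of at most $100\ell|c|$ vertices. So (A1)--(A3) hold with a constant $K$ depending only on $\ell$.

\subsection{Proof of Proposition \ref{step}}

For a finite interval $W\subset\Z$, let $I(W)$ be the complex of the path on $W$. It has vertices $v_n$ in degree $0$, edges $e_n=[n,n+1]$ in degree $1$, and $\partial e_n=v_n+v_{n+1}$. Let $I^*(W)$ be its transpose, with the vertices in degree $1$ and the edges in degree $0$. We give $v_n$ and $e_n$ the coordinate $n$. Both complexes have one-dimensional homology. It is generated by any vertex in $I(W)$, and by the sum $\mathbf 1$ of all vertices in $I^*(W)$.

We use the following elementary fact. Suppose that a finite-dimensional complex over $\F$ has one-dimensional homology, and that $\iota$ and $\pi$ are chain maps from and to $\F$ (placed in the appropriate degree) with $\pi\iota=1$. Then there is a map $h$ of degree one with
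\begin{equation}
1+\iota\pi=\partial h+h\partial,\qquad h\iota=0,\quad\pi h=0,\quad h^2=0 .
\label{contraction}
\end{equation}
Indeed, $\ker\pi$ is acyclic, hence a direct sum of isomorphisms $\F\to\F$, and $h$ inverts them. We set
\[
d=27\cdot300+4,\qquad m=2(1+d+d^2),\qquad\ell=1200m^2 .
\]

\subsubsection{Thickening}

Let $D=I(W)\otimes I^*(W)$, $W=\{1,\dots,m\}$, with degrees lowered by one, so that they are $-1,0,1$. Its homology is generated by $\iota_D(1)=v_1\otimes\mathbf 1$. Define chain maps $\pi_{D,i}:D\to\F$ by $\pi_{D,i}(v_n\otimes v_{n'})=\delta_{n'i}$, and zero on the other cells. Then $\pi_{D,i}\iota_D=1$, and we choose $h_{D,i}$ as in (\ref{contraction}).

Let $\widetilde C$ be the part of $C\otimes D$ in degrees $0,1,2$, each cell being located at the position of its first factor. The maps $\tilde\iota=1\otimes\iota_D$, $\tilde\pi_i=1\otimes\pi_{D,i}$ and $\tilde h_i=1\otimes h_{D,i}$ have range zero. They satisfy (\ref{homotopy}), since that identity involves only the degrees $0,1,2$. A cell of $\widetilde C$ is mapped to a cell by at most one $\tilde\pi_i$, and to zero by the others. Therefore
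\begin{equation}
\sum_{i=1}^m|\tilde\pi_is|\le|s| .
\label{thick}
\end{equation}
The load of $\widetilde C$ is at most $\ell$. Each row and each column of its boundary matrix has at most $d$ nonzero entries. It is essential that $d$ does not depend on $m$.

\subsubsection{Layering}

From now on $x,q,z$ denote cells of $\widetilde C$ of degree $0,1,2$. Choose labels $\chi(u)\in\{0,\dots,\ell-1\}$ that are different for cells of $\widetilde C$ at the same site. For a cell $u$ of degree $i$, and for $n=0,1,2$, put
\[
\xi(u)=\ell y_i(u)+\chi(u),\qquad
W_n(u)=\big\{t\in\Z:\ |\lfloor t/\ell\rfloor-y_n(u)|\le r_i\big\},
\]
where $r_1=1$ and $r_0=r_2=2$. We replace each cell by a {\it layer},
\begin{gather*}
\Lambda_x=I(W_1(x))\otimes I(W_2(x)),\qquad
\Lambda_q=I^*(W_0(q))\otimes I(W_2(q)),\\
\Lambda_z=I^*(W_0(z))\otimes I^*(W_1(z)).
\end{gather*}
The layer of a cell $u$ of degree $i$ is placed in the plane whose $i$-th coordinate is $\xi(u)$. The other two coordinates of its cells are those of the two tensor factors. Its homology is one-dimensional and lies in degree $i$.

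As a graded vector space, $C'$ is the direct sum of the layers. The cells of $\Lambda_u$ lie within distance $3\ell$ of $\ell y(u)$. If a given site lies in the layer of a cell $u$ of degree $i$, then $y_i(u)$ and $\chi(u)$ are determined, and at most $25$ positions $y(u)$ are possible. Each layer has at most four cells at a site. So the load of $C'$ is at most $3\cdot25\cdot4=300$.

Let $\partial_0$ be the sum of the boundary maps of the layers. Write $\av{t,f}$ for the coefficient of the vertex $v_t$ in $f$. For $q\in\partial z$ and for $x\in\partial q$ we define
\begin{align*}
g_{qz}:\Lambda_z\to\Lambda_q,&\qquad f\otimes f'\mapsto\av{\xi(q),f'}\;f|_{W_0(q)}\otimes v_{\xi(z)},\\
g_{xq}:\Lambda_q\to\Lambda_x,&\qquad f\otimes f'\mapsto\av{\xi(x),f}\;v_{\xi(q)}\otimes f' .
\end{align*}
These formulas make sense because $W_0(q)\subset W_0(z)$, $W_2(q)\subset W_2(x)$, $\xi(x)\in W_0(q)$, $\xi(z)\in W_2(q)$, and $\xi(q)\in W_1(x)\cap W_1(z)$. Restriction is a chain map, being the transpose of an inclusion. Hence both maps commute with $\partial_0$.

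For given $x$ and $z$, the number of cells $q\in\partial z$ with $x\in\partial q$ is even. So the sum of the $v_{\xi(q)}$ over these $q$ is the boundary of a chain $\sum_n\gamma_ne_n$, which lies in $W_1(x)\cap W_1(z)$. Define $\lambda:I^*(W_1(z))\to I(W_1(x))$ by $\lambda v_n=\gamma_ne_n$ and $\lambda e_n=\gamma_nv_{n+1}$. Then $\partial\lambda+\lambda\partial$ vanishes on edges, and it maps $v_n$ to $(\gamma_{n-1}+\gamma_n)v_n$. Thus
\[
(\partial\lambda+\lambda\partial)f'=\sum_q\av{\xi(q),f'}\,v_{\xi(q)} .
\]
If there is at least one such $q$, we put
\[
g_{xz}:\Lambda_z\to\Lambda_x,\qquad f\otimes f'\mapsto\av{\xi(x),f}\;\lambda f'\otimes v_{\xi(z)},
\]
and otherwise $g_{xz}=0$. It follows that $\partial_0g_{xz}+g_{xz}\partial_0=\sum_qg_{xq}g_{qz}$.

Let $g$ be the sum of all the maps $g_{qz},g_{xq},g_{xz}$. It has degree $-1$ and range one, and the identities just proven say that $(\partial_0+g)^2=0$. We take $\partial=\partial_0+g$ as the boundary map of $C'$.

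\subsubsection{Verification of (a)--(c)}

Choose maps satisfying (\ref{contraction}) in each layer, and identify the homology of $\Lambda_u$ with $\F u$. Their direct sums $\iota_0,\pi_0,h_0$ relate $(C',\partial_0)$ to the graded space $\widetilde C$ with zero differential. We use the homological perturbation lemma [G, Cr] in the following form. Suppose that $(\partial_0+g)^2=0$ and that $gh_0$ is nilpotent, and put $G=\sum_{n\ge0}(gh_0)^ng$. Then $\pi_0G\iota_0$ is a differential, the maps
\[
\hat\iota=\iota_0+h_0G\iota_0,\qquad\hat\pi=\pi_0+\pi_0Gh_0
\]
are chain maps for this differential and $\partial=\partial_0+g$, and with $\hat h=h_0+h_0Gh_0$ one has $\hat\pi\hat\iota=1$ and $1+\hat\iota\hat\pi=\partial\hat h+\hat h\partial$.

In our case $G=g+gh_0g$, because $g$ lowers the degree of the cell that labels the layer. The map $\pi_0G\iota_0$ has degree $-1$, so it has no component from a cell $z$ to a cell $x$. Furthermore, $g_{qz}$ and $g_{xq}$ map the generators of homology to each other:
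\[
\mathbf 1\otimes\mathbf 1\mapsto\mathbf 1\otimes v_{\xi(z)},\qquad
\mathbf 1\otimes v_n\mapsto v_{\xi(q)}\otimes v_n .
\]
Hence $\pi_0G\iota_0$ is the boundary map of $\widetilde C$.

The maps $\hat\iota,\hat\pi,\hat h$ lead from a cell $u$, or its layer, only to cells reached from $u$ in at most two boundary steps, or to their layers. There are at most $1+d+d^2=m/2$ such cells, all within distance two of $u$. So $\hat\iota$ and $\hat\pi$ have range $5\ell$, $\hat h$ has range $8\ell$, and $|\hat\pi s|\le(m/2)|s|$. The maps
\[
\iota=\hat\iota\,\tilde\iota,\qquad\pi_i=\tilde\pi_i\hat\pi,\qquad h_i=\hat h+\hat\iota\,\tilde h_i\hat\pi
\]
now satisfy (a). By (\ref{thick}), $\sum_i|\pi_is|\le(m/2)|s|$, which gives (b).

For (c), consider first a single layer and a $\partial_0$-cycle of degree one in it, supported in a cube of radius $r'\le\ell+4$. In each of the two tensor factors, take the subcomplex spanned by the cells whose coordinate lies in the corresponding side of the cube, together with the cells in their boundaries. It has no homology in degree one. For $I(W)$ this is clear. For $I^*(W)$ it holds because $|W|\ge3\ell>2r'+1$, so that the subcomplex does not contain $\mathbf 1$. By the K\"unneth formula, the tensor product of the two subcomplexes has homology only in degree zero. Our cycle is therefore the $\partial_0$-boundary of a chain in the cube of radius $r'+1$.

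Now let $f$ be a $1$-cycle of $C'$ as in (c). Its components in the layers $\Lambda_z$ are $\partial_0$-cycles. They can thus be removed by adding the $\partial$-boundary of a chain within radius $r+1$. The resulting cycle lies within radius $r+2$, and its components in the layers $\Lambda_q$ are $\partial_0$-cycles. We remove them with a chain within radius $r+3$. The remaining cycle lies in the layers $\Lambda_x$, and it bounds a chain within radius $r+5$. This proves (c).

It remains to consider the dual complexes. Exchanging the two factors identifies $D$ with its transpose, so the dual of $\widetilde C$ is the thickening of $C^*$. After exchanging the coordinate axes $0$ and $2$, the layers of $(C')^*$ are those that our construction assigns to $\widetilde C^*$, and the transposes of $g_{qz}$ and $g_{xq}$ are given by the formulas for $g_{xq}$ and $g_{qz}$, respectively. The only difference is that $\lambda$ is replaced by its transpose. The proof of (a)--(c) did not use the form of $g_{xz}$. It used only that $g_{xz}$ has range one, that it vanishes unless $x$ and $z$ share a cell $q$, and that $\partial^2=0$. These properties are preserved by transposition. Proposition \ref{step}, and with it Theorem \ref{codes}, is proven.\qed

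\end{document}
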